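\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\begin{document}

\title{Explicit point sets with nearly optimal discrepancy for balls in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a formula for $m$ points in the $d$ dimensional torus whose discrepancy with respect to all balls is at most $cm^{-1/2+O(d^{-1}\log d)}$. No point set can do better than $m^{-1/2-1/(2d)}$, so the exponent is asymptotically optimal as the dimension grows. We also exhibit, in every dimension, a lattice for which the remainder in the lattice point problem for balls of radius $R$ is $O(R^{3d/5})$.
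\end{abstract}

Let $\mathcal P$ be a collection of $m$ points, possibly repeated, in the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with $d\geq2$. Its discrepancy with respect to balls is
\[
D(\mathcal P)=\sup_{\Omega}\left|\mu(\Omega)-m^{-1}\sum_{x\in\mathcal P}\chi_\Omega(x)\right|,
\]
where $\mu$ is the Lebesgue measure and $\Omega$ runs over all balls of radius less than $1/2$. The smallest value of this quantity is known up to a logarithm, by the work of J.~Beck:
\begin{equation}\label{beck}
c_1m^{-1/2-1/(2d)}\leq\inf_{\mathcal P}D(\mathcal P)\leq c_2m^{-1/2-1/(2d)}\log^{1/2}(m).
\end{equation}
See \cite{Beck,BC,Montgomery}. The upper bound is probabilistic. It can be turned into a search algorithm, but it does not say where the points are, and one would like to know how close one can get with points given by a formula. The same question on the two dimensional sphere is studied in \cite{LPS,ABD}, and its mean square version has recently been settled in \cite{BMO}.

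The usual tool for a concrete point set is the Erd\H{o}s Tur\'an inequality. The general form due to L.~Colzani, G.~Gigante and G.~Travaglini \cite{CGT} bounds the discrepancy on a ball by a constant times
\begin{equation}\label{et}
R^{-1}+\sum_{0<|k|<R}|k|^{-(d+1)/2}\left|m^{-1}\sum_{x\in\mathcal P}e(k\cdot x)\right|,
\end{equation}
where $e(t)=\exp(2\pi it)$ and $R>0$ is arbitrary. These authors deduce the bound $m^{-2/(d+1)}$ for the cubic grid and, up to logarithms, for almost every arithmetic progression, and they compare it with (\ref{beck}). The two exponents drift apart as the dimension grows: one tends to $0$ and the other to $1/2$. For the grid most of this loss is real, since for $d\geq5$ its discrepancy has exact order $m^{-2/d}$. Moreover, no other choice of points gives (\ref{et}) a smaller order than $m^{-2/(d+1)}$ (Remark \ref{limit} below). We do not know of any published explicit construction with an exponent that stays away from zero.

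In this paper the gap in the exponent is reduced to $O(d^{-1}\log d)$. The first section replaces the linear phases in (\ref{et}) by quadratic ones. The second contains the construction and the main result (see Theorem \ref{main} and Corollary \ref{allm}).

\begin{theorem}\label{intro1}
For every $m$ there is an explicit collection $\mathcal P$ of $m$ points in $\mathbb T^d$ such that, for every $\varepsilon>0$,
\[
D(\mathcal P)\leq c(d,\varepsilon)\,m^{-\vartheta+\varepsilon},\qquad
\vartheta=\frac{d}{2d+4+6\lfloor\log_2d\rfloor}.
\]
\end{theorem}

Here explicit has its strongest meaning. Once a prime $p$ of the right size is fixed, nothing is left to choose, and each point is computed from its index by $O(d\log d)$ arithmetic operations. Every coordinate has the form $n/p+a/(p+b)$, where $n$, $a$, $b$ are sums of powers modulo $p$.

In the third section we ask what can be done with a lattice. For a lattice $\Lambda$ in $\mathbb R^d$, consider the number of its points in a ball of radius $R$, minus the expected number. If $d\geq5$ this remainder is $O(R^{d-2})$, and the order is attained when the associated quadratic form is rational. See \cite{BG,Gotze} and the survey \cite{IKKN}. In 1928 V.~Jarn\'ik \cite{Jarnik} proved that for $d\geq4$, balls centered at the origin and almost every rectangular lattice, the remainder is $O(R^{d/2+\varepsilon})$. For individual lattices, the largest saving over the volume that we know of is a power $R^{O(\sqrt d)}$, which comes from the results of B.~Divi\v s and B.~Nov\'ak \cite{DN} on forms made of large rational blocks. We obtain a saving proportional to the dimension (see Theorem \ref{lattice} and Corollary \ref{cube}).

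\begin{theorem}\label{intro2}
Let $F\subset\mathbb R$ be a cyclic number field of degree $d$, with ring of integers $\mathcal O$ and Galois group generated by $\sigma$, and let
\[
\Lambda=\left\{\left(2^{1/2}\sigma(\xi),\,2^{2/2}\sigma^2(\xi),\ldots,2^{d/2}\sigma^d(\xi)\right):\ \xi\in\mathcal O\right\}.
\]
If $v$ is the covolume of $\Lambda$, then for every ball $\Omega$ of radius $R\geq1$,
\[
\left|\#(\Lambda\cap\Omega)-v^{-1}\mu(\Omega)\right|\leq c(F)\,R^{3d/5}.
\]
\end{theorem}

\begin{theorem}\label{intro3}
For large $R$, the $m$ points of $R^{-1}\Lambda$ in the cube $[0,1)^d$ have discrepancy at most $c(F)\,m^{-2/5}\log^d(m)$ in $\mathbb T^d$.
\end{theorem}

The exponent $2/5$ beats that of the grid as soon as $d\geq6$, and Theorem \ref{intro1} takes over when $d\geq81$. Neither result reaches the exponent in (\ref{beck}), or even the exponent $1/2$ of independent random points, in a fixed dimension. What they show is that the limiting value $1/2$ can be attained by a formula.

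\section{An inequality with quadratic phases}

Constants $c$ may depend on $d$, $\varepsilon$ and $F$, and may change from line to line. Fix a smooth function $0\leq w\leq1$ on $\mathbb R$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For real $t$ define
\[
\varphi_t(x)=w(x)e(tx^2),\qquad \Phi_t(x_1,\ldots,x_d)=\prod_{i=1}^d\varphi_t(x_i).
\]
We shall use three standard estimates, see \cite[Chapter VIII]{Stein}. If $g$ is supported in $[-2,2]$ and has total variation at most $1$, van der Corput's lemma gives
\begin{equation}\label{vdc}
\left|\int_{\mathbb R}g(x)e(tx^2-\omega x)\,dx\right|\leq
\begin{cases}
c|t|^{-1/2}&\text{for every }\omega,\\
c|\omega|^{-1}&\text{if }|\omega|\geq8|t|.
\end{cases}
\end{equation}
Repeated integration by parts gives, for every $N\geq0$,
\begin{equation}\label{parts}
|\widehat{\varphi}_t(\omega)|\leq c(N)|\omega|^{-N}\qquad\text{if }|\omega|\geq8|t|.
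\end{equation}

The next inequality follows from one sided approximation, as in \cite{CGT}, but applied to the single variable $|x-z|^2$. It is a form of the smoothing inequality of C.-G.~Esseen \cite{Esseen}, which is also the starting point of \cite{BG,Gotze}.

\begin{theorem}\label{quadratic}
Let $\nu$ be a locally finite positive measure and let $0\leq H\leq1$ be a measurable function on $\mathbb R^d$. Let $\Omega$ be a ball with center $z$ and radius at most $1$, and set
\[
\mathcal E(t)=\int_{\mathbb R^d}\Phi_t(x-z)\,d\nu(x)-\int_{\mathbb R^d}\Phi_t(x-z)H(x)\,dx.
\]
Then, for every $T\geq1$,
\[
\left|\nu(\Omega)-\int_\Omega H(x)\,dx\right|\leq cT^{-1}+c\int_{-T}^{T}\frac{|\mathcal E(t)|}{1+|t|}\,dt.
\]
\end{theorem}

\begin{proof}
We may assume $z=0$, so that $\Omega=\{|x|^2\in I\}$ for an interval $I\subset[0,1]$. The functions of Beurling and Selberg \cite[Chapter 1]{Montgomery} are continuous integrable functions $A\leq\chi_I\leq B$ with $\int(B-A)=2/T$, whose Fourier transforms vanish outside $[-T,T]$. For $|t|\leq T$,
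\[
|\widehat A(t)|,\ |\widehat B(t)|\leq|\widehat\chi_I(t)|+2T^{-1}\leq c(1+|t|)^{-1}.
\]
Since $\Phi_0$ is non negative and equal to $1$ on $\Omega$,
\[
\Phi_0(x)A(|x|^2)\leq\chi_\Omega(x)\leq\Phi_0(x)B(|x|^2)=\int_{-T}^T\widehat B(t)\Phi_t(x)\,dt.
\]
Hence
\[
\nu(\Omega)-\int_\Omega H(x)\,dx\leq\int_{\mathbb R^d}\Phi_0(x)(B-A)(|x|^2)\,dx+\int_{-T}^T\widehat B(t)\mathcal E(t)\,dt.
\]
In polar coordinates, the first integral on the right is at most
\[
c\int_0^{4d}(B-A)(u)\,u^{d/2-1}\,du\leq cT^{-1}.
\]
The bound from below is obtained by exchanging $A$ and $B$.
\end{proof}

\begin{remark}\label{limit}
The quantity (\ref{et}) is always at least $cm^{-2/(d+1)}$. This is clear if $R\leq Cm^{2/(d+1)}$. If $\Psi(k)\leq1$ denotes the modulus of the normalized exponential sum, the lemma of Cassels and Montgomery \cite[Chapter 5]{Montgomery} gives
\[
\sum_{0<|k|<R}\Psi(k)\geq\sum_{0<|k|<R}\Psi(k)^2\geq cm^{-1}R^d-1.
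\]
So, if $R>Cm^{2/(d+1)}$ with $C$ large, the sum in (\ref{et}) is at least $cm^{-1}R^{(d-1)/2}\geq cm^{-2/(d+1)}$.
\end{remark}

\section{Explicit points on the torus}

A shifted grid of $p$ points on the circle integrates $\varphi_t$ almost exactly when $|t|\leq p/8$. For larger $t$ it gives square root cancellation on average over $p^2$ suitable shifts. Independent shifts in all the coordinates would need $p^{3d}$ points to reach the error $p^{-d/2}$. We shall instead read the shifts from about $\log_2d$ registers, which are scrambled by the grid variables themselves.

Let $s=1+\lfloor\log_2d\rfloor$, and let $p>3s+1$ be a prime. For $1\leq i\leq d$, let $2^{\kappa(i)-1}$ be the largest power of $2$ dividing $i$. Thus $1\leq\kappa(i)\leq s$, and the values of $\kappa$ are $1,2,1,3,1,2,1,4,\ldots$. Between two integers with the same value of $\kappa$ there is one with a larger value. Therefore, \emph{on every set of consecutive integers $\kappa$ attains its maximum exactly once.}

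An element $u$ of the group $G=(\mathbb F_p^3)^s$ consists of $s$ triples $u[1],\ldots,u[s]$. For $1\leq k\leq s$ and $h\in\mathbb F_p$, define $\gamma_k(h)\in G$ by
\[
\gamma_k(h)[l]=
\begin{cases}
(h,0,0)&\text{if }l=k,\\
(h^{3l-1},h^{3l},h^{3l+1})&\text{if }l\neq k.
\end{cases}
\]
Identify $\mathbb F_p$ with $\{0,1,\ldots,p-1\}$ and define $X:\mathbb F_p^3\to\mathbb T$ by
\[
X(n,a,b)=\frac np+\frac a{p+b}.
\]
To every $u\in G$ and $h_2,\ldots,h_d\in\mathbb F_p$ associate the point of $\mathbb T^d$ with coordinates
\begin{equation}\label{points}
x_i=X\left(u_i[\kappa(i)]\right),\qquad u_i=u+\sum_{j=2}^i\gamma_{\kappa(j)}(h_j),\qquad 1\leq i\leq d.
\end{equation}
Let $\mathcal P_p$ be the collection of these $p^{d+3s-1}$ points.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a constant $c$, independent of $p$, such that $D(\mathcal P_p)\leq cp^{-d/2+\varepsilon}$.
\end{theorem}

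The proof needs two lemmas. The first is one dimensional. It combines Weyl's differencing with the use of fractions with varying denominator, as in \cite{AIKPS}.

\begin{lemma}\label{circle}
Let $0<\varepsilon<1$ and $g_t(y)=p^{-1}\sum_{n\in\mathbb Z}\varphi_t(y+n/p)$.

(i) If $|t|\leq p/8$, then $|g_t(y)-\widehat\varphi_t(0)|\leq cp^{-d}$ for every real $y$.

(ii) If $p/8\leq|t|\leq p^d$, then for every real $z$,
\[
p^{-2}\sum_{a,b=0}^{p-1}\left|g_t\left(\frac a{p+b}-z\right)\right|^2\leq cp^{-1+\varepsilon}.
\]
\end{lemma}

\begin{proof}
By Poisson summation $g_t(y)=\sum_k\widehat\varphi_t(kp)e(kpy)$, and (i) follows from (\ref{parts}). To prove (ii), for an integer $h$ set
\[
\psi_h(x)=\varphi_t(x+h/p)\overline{\varphi_t(x)}=w(x+h/p)\,w(x)\,e\left(2thx/p+th^2/p^2\right).
\]
This function vanishes if $|h|>4p$, and $|\widehat\psi_h(\omega)|\leq c(1+|\omega-2th/p|)^{-3}$. By Poisson summation again,
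\[
|g_t(y)|^2=p^{-2}\sum_{h}\sum_n\psi_h(y+n/p)=p^{-1}\sum_{|h|\leq4p}\sum_{k\in\mathbb Z}\widehat\psi_h(kp)e(kpy).
\]
Put $q=p+b$ and, by positivity, extend the sum over $a$ to all residues modulo $q$. This sum annihilates the terms in which $q$ does not divide $kp$. So the quantity in (ii) is at most
\[
cp^{-2}\sum_{|h|\leq4p}\sum_{k\in\mathbb Z}\left(1+|kp-2th/p|\right)^{-3}N(k),
\]
where $N(k)$ is the number of $q$ with $p\leq q<2p$ that divide $kp$.

Since $N(0)=p$ and $|2t/p|\geq1/4$, the terms with $k=0$ contribute at most $cp^{-1}$. If $k\neq0$, the divisor bound and $|2th/p|\leq8p^d$ give
\[
N(k)\leq c|kp|^{\varepsilon/d}\leq cp^{\varepsilon}\left(1+|kp-2th/p|\right).
\]
Hence for each $h$ the sum over $k\neq0$ is at most $cp^\varepsilon$, and these terms contribute at most $cp^{-1+\varepsilon}$.
\end{proof}

The second lemma says that the triples in (\ref{points}) are as good as independent ones for our purpose. It belongs to the theory of bias amplification by walks on expander graphs. The splitting of each step into a projection and a small error, and the analysis of the runs between consecutive projections, come from that theory, in particular from the work of A.~Ta-Shma \cite{TaShma}. See also \cite{HMZ}. The sequence $\kappa$ is the standard conflict free coloring of intervals \cite{ELRS}. It is also the transition sequence of the Gray code, and Gray codes have been brought into Ta-Shma's construction in \cite{CC}.

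\begin{lemma}\label{product}
Let $f_1,\ldots,f_d$ be functions on $\mathbb F_p^3$ with $|f_i|\leq1$. Set $f_i^*(a,b)=p^{-1}\sum_nf_i(n,a,b)$ and, with $u_i$ as in (\ref{points}),
\[
S=p^{-(d+3s-1)}\sum_{u,h_2,\ldots,h_d}\ \prod_{i=1}^df_i\left(u_i[\kappa(i)]\right).
\]

(i) If $|\lambda_i|\leq1$ and $|f_i^*(a,b)-\lambda_i|\leq\eta$ for all $i,a,b$, then $|S-\lambda_1\cdots\lambda_d|\leq d\eta$.

(ii) If $\eta\geq0$ and $p^{-2}\sum_{a,b}|f_i^*(a,b)|^2\leq\eta^2$ for all $i$, then
\[
|S|\leq\eta\left(\eta+3sp^{-1/2}\right)^{d-1}.
\]
\end{lemma}

\begin{proof}
The variable $h_i$ does not enter the factors with index smaller than $i$, and in the $i$th factor it only translates the first entry of the triple. Averaging over $h_d$ therefore turns $f_d$ into $f_d^*$, which can be replaced by $\lambda_d$ with error at most $\eta$. Repeating this with $h_{d-1},\ldots,h_2$ and finally with $u$ proves (i).

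For (ii) we work in $L^2(G)$, with the uniform probability measure. Let $M_i$ be the multiplication by $f_i(u[\kappa(i)])$, so that $\|M_i\|\leq1$, and let
\[
W_i\phi(u)=p^{-1}\sum_{h\in\mathbb F_p}\phi\left(u+\gamma_{\kappa(i)}(h)\right).
\]
Let $P_i$ be the orthogonal projection onto the functions which depend only on the last two entries of $u[\kappa(i)]$, and let $\Pi$ be the orthogonal projection onto the constants. Then
\begin{equation}\label{operators}
S=\left\langle P_1M_1W_2M_2\cdots W_dM_d\,\Pi\,1,\,1\right\rangle.
\end{equation}

\noindent\textit{Claim.} The operator $E_i=W_i-P_i$ has norm at most $\rho=3sp^{-1/2}$.

The characters $e(\xi\cdot u/p)$, with $\xi\in G$, are eigenfunctions of both $W_i$ and $P_i$. The eigenvalue of $W_i$ is $p^{-1}\sum_he(\xi\cdot\gamma_{\kappa(i)}(h)/p)$. The non zero entries of $\gamma_{\kappa(i)}(h)$ are distinct powers of $h$, with exponents between $1$ and $3s+1<p$. Hence $\xi\cdot\gamma_{\kappa(i)}(h)$ is the zero polynomial exactly when $\xi$ is supported on the last two entries of the triple $\kappa(i)$. In this case both eigenvalues are $1$. Otherwise the eigenvalue of $P_i$ is $0$, and that of $W_i$ has modulus at most $\rho$. Indeed, by Weil's theorem \cite{Weil}, a complete exponential sum modulo $p$ with a polynomial phase of degree $1\leq r<p$ has modulus at most $(r-1)p^{1/2}$.

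\medskip\noindent\textit{Claim.} Let $1\leq i<k\leq d+1$, and let either $P=\Pi$, or $k\leq d$ and $P=P_k$. Then the operator
\[
Z=P_iM_i\,(E_{i+1}M_{i+1})\cdots(E_{k-1}M_{k-1})\,P
\]
has norm at most $\eta\rho^{k-i-1}$.

The factors $E$ account for $\rho^{k-i-1}$, and we have to find the factor $\eta$. Let $Q_l$ be the operator that averages over the triple $u[l]$. It commutes with every $E_j$, since both are diagonal on the characters. If $\kappa(j)\neq l$, it also commutes with $M_j$, and $Q_lP_j=P_jQ_l=P_j$. If $\kappa(j)=l$, then $Q_lP_j=\Pi$. Finally, $Q_l\Pi=\Pi$.

Let $j$ be the unique index at which $\kappa$ is largest, among $i,\ldots,k-1$ if $P=\Pi$, and among $i,\ldots,k$ if $P=P_k$. Put $l=\kappa(j)$. There are three cases.

If $i<j<k$, then $P_i=P_iQ_l$ and $P=Q_lP$, and these two copies of $Q_l$ can be moved next to $M_j$. The operator $Q_lM_jQ_l$ is $Q_l$ times the mean of $f_j$. This mean has modulus at most $\eta$.

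If $j=i$, then $P=Q_lP$, and $Q_l$ can be moved to the left until it meets $M_i$. Since $Q_l\phi$ does not depend on $u[l]$, one has $P_iM_iQ_l\phi=\langle\phi,1\rangle f_i^*$. Hence $\|P_iM_iQ_l\|\leq\eta$.

If $j=k$, then $P=P_k$ and $P_i=P_iQ_l$, and $Q_l$ can be moved to the right until it meets $P_k$. Since $Q_lP_k=\Pi$, the operator $Z$ is unchanged when $P$ is replaced by $\Pi$. For $P=\Pi$ only the first two cases occur, and the claim is proved.

\medskip
Now substitute $W_i=P_i+E_i$ in (\ref{operators}) and expand. Consider a term in which $r$ of the $d-1$ operators $W_i$ are replaced by $P_i$. As $P_i^2=P_i$, it is a product of $r+1$ operators of the form $Z$, which contain $d-1-r$ factors $E$ in all. Hence
\[
|S|\leq\sum_{r=0}^{d-1}\binom{d-1}{r}\eta^{r+1}\rho^{d-1-r}=\eta(\eta+\rho)^{d-1}.
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\varepsilon<1$. Let $m=p^{d+3s-1}$, and let $\nu$ be the periodic measure on $\mathbb R^d$ which gives mass $1/m$ to every lift of every point of $\mathcal P_p$. We apply Theorem \ref{quadratic} with $H=1$ and $T=p^d$, to a ball with center $z$. Define
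\[
f_i(n,a,b)=\frac14\sum_{k\in\mathbb Z}\varphi_t\left(X(n,a,b)+k-z_i\right).
\]
At most four terms are non zero, so $|f_i|\leq1$. Moreover,
\[
f_i^*(a,b)=\frac14\,g_t\left(\frac a{p+b}-z_i\right),\qquad \mathcal E(t)=4^dS-\widehat\varphi_t(0)^d.
\]
If $|t|\leq p/8$, parts (i) of the two lemmas, with $\lambda_i=\widehat\varphi_t(0)/4$, give $|\mathcal E(t)|\leq cp^{-d}$. If $p/8\leq|t|\leq p^d$, parts (ii) give $|S|\leq cp^{-d(1-\varepsilon)/2}$, and (\ref{vdc}) gives $|\widehat\varphi_t(0)|^d\leq cp^{-d/2}$. All the constants are independent of $z$. Therefore
\[
D(\mathcal P_p)\leq cp^{-d}+cp^{-d(1-\varepsilon)/2}\log(p),
\]
and $\varepsilon$ is arbitrary.
\end{proof}

Since $\vartheta=d/(2(d+3s-1))$, this is Theorem \ref{intro1} for $m=p^{d+3s-1}$. The general case follows by taking unions.

\begin{corollary}\label{allm}
For every $m$, a union of collections $\mathcal P_p$ and of a bounded number of copies of the origin has $m$ points and discrepancy at most $cm^{-\vartheta+\varepsilon}$.
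\end{corollary}

\begin{proof}
Let $r=d+3s-1$ and $m_0=m$. As long as $m_j>(6s+2)^r$, take the collection $\mathcal P_p$ for the largest prime $p$ with $p^r\leq m_j$, and set $m_{j+1}=m_j-p^r$. By Bertrand's postulate $p>m_j^{1/r}/2>3s+1$, so $m_{j+1}\leq(1-2^{-r})m_j$. Place the points left at the end at the origin. By Theorem \ref{main}, the union $\mathcal P$ satisfies
\[
mD(\mathcal P)\leq c+c\sum_jm_j^{1-\vartheta+\varepsilon}\leq cm^{1-\vartheta+\varepsilon}.
\]
\end{proof}

\begin{remark}
Curvature is essential here. Each coordinate in $\mathcal P_p$ takes at most $p^3$ values, so some hyperplane carries a proportion at least $p^{-3}$ of the points. For this reason stereographic projection does not carry Theorem \ref{main} over to the family of all caps on a sphere.
\end{remark}

\section{Lattice points in balls}

Real cyclic fields exist in every degree $d$. For example, if $q\equiv1\pmod{2d}$ is a prime, one can take the subfield of degree $d$ of $\mathbb Q(\cos(2\pi/q))$. Let $F$, $\mathcal O$, $\sigma$, $\Lambda$ and $v$ be as in Theorem \ref{intro2}, and let $\Delta$ be the discriminant of $F$. For $\xi\in F$ write $\xi_i=\sigma^i(\xi)$, so that $\xi_{d+1}=\xi_1$. The lattice dual to $\Lambda$ is
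\[
\Lambda^*=\left\{\left(2^{-1/2}\eta_1,\ldots,2^{-d/2}\eta_d\right):\ \eta\in\mathcal O^*\right\},
\]
where $\mathcal O^*$ is the inverse different. This is a fractional ideal of norm $1/\Delta$, stable under $\sigma$. In particular,
\begin{equation}\label{norm}
|\zeta_1\cdots\zeta_d|\geq\Delta^{-1}\qquad\text{for every }\zeta\in\mathcal O^*,\ \zeta\neq0.
\end{equation}
Let $8c_0$ be the minimum of $\max_i|y_i|$ over the non zero $y\in\Lambda^*$. Let $\nu_R$ be the measure which gives mass $vR^{-d}$ to each point of $R^{-1}\Lambda$. After a dilation, Theorem \ref{intro2} is contained in the following.

\begin{theorem}\label{lattice}
For every $R\geq1$ and every ball $\Omega$ of radius at most $1$,
\[
|\nu_R(\Omega)-\mu(\Omega)|\leq cR^{-2d/5}.
\]
\end{theorem}

As in \cite{Gotze}, Weyl's differencing reduces the problem to counting the short vectors of a lattice in $\mathbb R^{2d}$ which depends on $t$. The new point is that, thanks to the geometric weights in $\Lambda$, there is a non zero algebraic number in which $t$ cancels from all conjugates but one. This number is a twisted determinant, similar in spirit to the folded Wronskians of \cite{GK}.

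\begin{lemma}\label{count}
If $R\geq1$ and $|t|\geq c_0R$, then every cube of side $1$ in $\mathbb R^{2d}$ contains at most $c|t|^{1/2}$ points of the lattice
\[
\mathcal L=\left\{\left(x/R,\ Ry-2tx/R\right):\ x\in\Lambda,\ y\in\Lambda^*\right\}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=2t/R^2$, and for $(\xi,\eta)\in\mathcal O\times\mathcal O^*$ put $r_i=\eta_i-2^i\alpha\xi_i$, for $1\leq i\leq d$. The corresponding point of $\mathcal L$ has coordinates $2^{i/2}\xi_i/R$ and $2^{-i/2}Rr_i$. Fix $0<\delta<\min\{c_0,1/(8\Delta)\}$, and let $\mathcal S$ be the set of pairs with
\[
|\xi_i|\leq\delta R,\qquad|r_i|\leq\delta/R,\qquad1\leq i\leq d.
\]
A unit cube is covered by a bounded number of boxes so small that the difference of two points of $\mathcal L$ in the same box comes from $\mathcal S$. So it suffices to bound $V=\#\mathcal S$, and we may assume $V\geq2$.

\medskip\noindent\textit{Claim.} There is a pair $(\xi,\eta)\neq(0,0)$ with $|\xi_i|\leq2\delta R$ and $|r_i|\leq2\delta/R$ for all $i$, and with
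\[
|\xi_1|\leq4\delta R/V,\qquad|r_1|\leq4\delta/(RV).
\]

For two pairs in $\mathcal S$, the number $\xi\eta'-\xi'\eta$ belongs to $\mathcal O^*$. Its conjugates are $\xi_ir_i'-\xi_i'r_i$, of modulus at most $2\delta^2$, so it vanishes by (\ref{norm}). Hence the $V$ vectors $(\xi_1/R,Rr_1)$ lie on one line through the origin, inside the square $[-\delta,\delta]^2$. Two of them differ by at most $2\delta/(V-1)\leq4\delta/V$ in each coordinate. Take the difference of the corresponding pairs.

\medskip\noindent\textit{Claim.} For this pair, the element $\zeta=\xi\,\sigma(\eta)-2\,\sigma(\xi)\,\eta$ of $\mathcal O^*$ is not zero.

If $\xi=0$, then $|\eta_i|\leq2\delta$ for all $i$, and $\eta=0$ by (\ref{norm}). If $\eta=0$, then $|\xi_i|\leq\delta/(|\alpha|R)\leq\delta/(2c_0)<1$ for all $i$, and the algebraic integer $\xi$ is zero. Therefore $\xi\eta\neq0$. The norm of $2\sigma(\xi)\eta$ is $2^d$ times the norm of $\xi\sigma(\eta)$, so these two numbers are different.

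\medskip
It remains to estimate the conjugates $\zeta_i=\xi_i\eta_{i+1}-2\xi_{i+1}\eta_i$. If $1\leq i<d$, the terms containing $\alpha$ cancel, and
\[
\zeta_i=\xi_ir_{i+1}-2\xi_{i+1}r_i.
\]
Thus $|\zeta_i|\leq c$ for these $i$, and $|\zeta_1|\leq c/V$. The last conjugate is
\[
\zeta_d=\xi_dr_1-2\xi_1r_d+\left(2-2^{d+1}\right)\alpha\,\xi_1\xi_d,
\]
so $|\zeta_d|\leq c(1+|t|)/V\leq c|t|/V$. By (\ref{norm}), $\Delta^{-1}\leq c|t|V^{-2}$.
\end{proof}

\begin{lemma}\label{theta}
If $R\geq1$ and $|t|\geq c_0R$, then for all $z$ and $\omega$ in $\mathbb R^d$,
\[
\left|\int_{\mathbb R^d}\Phi_t(x-z)e(\omega\cdot x)\,d\nu_R(x)\right|\leq cR^{-d/2}|t|^{1/4}.
\]
\end{lemma}

\begin{proof}
For $h\in\Lambda$, let $\psi_h(x)=\Phi_t(x+h/R)\overline{\Phi_t(x)}$. Up to a constant of modulus one, this is $\Phi_0(x+h/R)\Phi_0(x)e(2th\cdot x/R)$. So it vanishes unless $\max_i|h_i|\leq4R$, and
\[
|\widehat\psi_h(Ry)|\leq c\left(1+|Ry-2th/R|\right)^{-d-1}.
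\]
Expand the square of the modulus of the integral as a double sum, and group the terms according to the difference $h$ of the two lattice points. The linear phase contributes a factor which depends only on $h$. By Poisson summation, the square is at most
\[
vR^{-d}\sum_{h\in\Lambda}\left|\int_{\mathbb R^d}\psi_h(x-z)\,d\nu_R(x)\right|\leq vR^{-d}\sum_{h\in\Lambda}\sum_{y\in\Lambda^*}|\widehat\psi_h(Ry)|.
\]
The double sum is dominated by the sum of $c(1+|b|)^{-d-1}$ over the points $(a,b)$ of $\mathcal L$ with $a\in[-4,4]^d$. Splitting into unit cubes and using Lemma \ref{count}, this is at most $c|t|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Apply Theorem \ref{quadratic} with $\nu=\nu_R$ and $H=1$. Suppose that $|t|\leq c_0R$. Then the largest coordinate of $Ry$ has modulus at least $8|t|$ for every non zero $y\in\Lambda^*$. Poisson summation and (\ref{parts}) give
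\[
|\mathcal E(t)|\leq\sum_{y\neq0}|\widehat\Phi_t(Ry)|\leq c\sum_{y\neq0}|Ry|^{-d-1}\leq cR^{-d}.
\]
If $|t|\geq c_0R$, then $|\widehat\Phi_t(0)|\leq cR^{-d/2}$ by (\ref{vdc}), and Lemma \ref{theta} applies. In both cases $|\mathcal E(t)|\leq cR^{-d/2}(1+|t|)^{1/4}$. Hence
\[
|\nu_R(\Omega)-\mu(\Omega)|\leq cT^{-1}+cR^{-d/2}T^{1/4},
\]
and we take $T=R^{2d/5}$.
\end{proof}

The lattice $R^{-1}\Lambda$ is not periodic with respect to $\mathbb Z^d$. To pass to the standard torus, and so prove Theorem \ref{intro3}, one has to cut it along the faces of a cube.

\begin{corollary}\label{cube}
Let $K=[0,1)^d$, let $R$ be large, and let $\mathcal P=K\cap R^{-1}\Lambda$ have $m$ points. Then $D(\mathcal P)\leq cm^{-2/5}\log^d(m)$.
\end{corollary}

\begin{proof}
Let $h_-\leq\chi_{[0,1)}\leq h_+$ be trapezoidal functions of height $1$, whose sloping parts lie over intervals of length $R^{-d}$ adjacent to $0$ and $1$. Let $h$ be either of them and $H(x)=\prod_ih(x_i)$. We apply Theorem \ref{quadratic} to this $H$ and to $d\nu=H\,d\nu_R$.

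\medskip\noindent\textit{Claim.} For all $t$ and $z$, $|\mathcal E(t)|\leq cR^{-d/2}(1+|t|)^{1/4}\log^d(R)$.

Since $|\widehat h(\omega)|\leq c\min\{1,|\omega|^{-1},R^d\omega^{-2}\}$, the integral of $|\widehat H|$ is at most $c\log^d(R)$. If $|t|\geq c_0R$, the claim follows by writing $H$ as a Fourier integral and using Lemma \ref{theta} for the first term of $\mathcal E(t)$, and (\ref{vdc}) for the second.

Let $|t|\leq c_0R$, and let $I_i$ be the Fourier transform of $h(x)\varphi_t(x-z_i)$. Then
\[
|I_i(\omega)|\leq c\min\left\{1,\ R^{1/2}|\omega|^{-1},\ R^d\omega^{-2}\right\}.
\]
The second bound follows from (\ref{vdc}), because $|t|^{-1/2}\leq8|t|^{1/2}|\omega|^{-1}$ when $|\omega|<8|t|$. The third holds because the derivative of $h(x)\varphi_t(x-z_i)$ has total variation at most $cR^d$. By Poisson summation,
\[
|\mathcal E(t)|\leq\sum_{y\in\Lambda^*,\ y\neq0}\ \prod_{i=1}^d|I_i(Ry_i)|.
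\]
By (\ref{norm}), a box with sides parallel to the axes and small enough volume contains at most one point of $\Lambda^*$. So any box $\{|y_i|\leq Y_i\}$ contains at most $cY_1\cdots Y_d$ non zero points. Group the points according to the least integers $n_i\geq0$ with $R|y_i|\leq2^{n_i}$. This gives
\[
|\mathcal E(t)|\leq c\left(R^{-1}\sum_{n=0}^{\infty}\min\left\{2^n,R^{1/2},R^d2^{-n}\right\}\right)^d\leq cR^{-d/2}\log^d(R),
\]
and the claim is proved.

\medskip
The two choices of $H$ enclose $\chi_K$, and their integrals differ by at most $cR^{-d}$. Hence Theorem \ref{quadratic}, with $T=R^{2d/5}$, gives
\[
|\nu_R(\Omega\cap K)-\mu(\Omega\cap K)|\leq cR^{-2d/5}\log^d(R)
\]
for every ball $\Omega$ in $\mathbb R^d$ of radius at most $1$. The claim with $t=0$ and $z$ the center of $K$ gives
\[
vR^{-d}m=\nu_R(K)=1+O\left(R^{-d/2}\log^d(R)\right).
\]
Finally, a ball of radius less than $1/2$ in the torus is a disjoint union of at most $2^d$ sets $\Omega\cap K$.
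\end{proof}

\begin{remark}
By Theorem \ref{intro2}, the positive definite form $\sum_i2^i\xi_i^2$ on $\mathcal O$ takes a value in every interval $[Y,Y+cY^{1-d/5}]$ with $Y\geq1$. For irrational forms in $d\geq5$ variables it is known that the gaps between consecutive values tend to zero \cite{BG,Gotze}. Here they do so like a power of $Y$ whose exponent grows linearly with $d$.
\end{remark}

\end{document}
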